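\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage{enumitem}

\newtheorem{teo}{Theorem}
\newtheorem{teosec}{Theorem}[section]
\newtheorem{lem}[teosec]{Lemma}
\newtheorem{prop}[teosec]{Proposition}
\newtheorem{cor}[teosec]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teosec]{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\numberwithin{equation}{section}

\title{The Exact Condition for Extinction of the Contact Process\\ in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which i.i.d.\ environments allow the contact process on $\zz^d$ to have a subcritical phase. Sites recover at i.i.d.\ rates $\delta_x$ and edges transmit the infection at rates $\lambda\kappa_e$, with the $\kappa_e$ i.i.d. For $d\geq2$ we prove that the critical value of $\lambda$ is positive if and only if $X=\log^+(1/\delta)+\log^+\kappa$ satisfies
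\[\int_0^\infty\big(u^d\,\PP(X>u)\big)^{2/(d+1)}\,\frac{du}{u}<\infty.\]
Thus a finite moment of $X$ of any order larger than $d$ is sufficient, and a finite moment of order $d$ is not. This closes the gap between Klein's extinction theorem and Andjel's survival theorem. For $d=1$ we show that the critical value is $\exp\EE\log(\delta/\kappa)$ up to a universal factor.
\end{abstract}

\section{Introduction}\label{sec:intr}

Attach a number $\delta_x\in(0,\infty)$ to each site $x\in\zz^d$ and a number $\kappa_e\in(0,\infty)$ to each nearest-neighbor edge $e$. These are independent random variables, the $\delta_x$ being copies of a variable $\delta$ and the $\kappa_e$ copies of a variable $\kappa$. They are sampled once and form the \emph{environment}, whose law we denote by $\PP$. Given the environment and a parameter $\lambda>0$, the contact process $\eta_t\in\{0,1\}^{\zz^d}$ makes the following transitions at each site $x$:
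\begin{center}
\begin{tabular}{ccclc}
$0$ & $\longrightarrow$ & $1$\hspace{.3in} & at rate & $\lambda\sum_{y\sim x}\kappa_{xy}\,\eta(y)$\\[2pt]
$1$ & $\longrightarrow$ & $0$\hspace{.3in} & at rate & $\delta_x$.
\end{tabular}
\end{center}
Sites in state 1 are called infected. We write $\pp$ for the law of the process in a fixed environment.

The process \emph{survives} if, started from a single infected site, it has infected sites at all times with positive $\pp$-probability. Otherwise it \emph{dies out}. All rates are positive, so the choice of the initial site is irrelevant, and by ergodicity survival has $\PP$-probability 0 or 1. Hence there is a deterministic $\lambda_c\in[0,\infty]$ such that the process dies out for $\lambda<\lambda_c$ and survives for $\lambda>\lambda_c$.

For the homogeneous process of \citet{harris}, comparison with a branching process gives $\lambda_c>0$. In a random environment this can fail. A site with small $\delta_x$ holds the infection for a time of order $1/\delta_x$, and during that time it infects sites at distance of order $\log(1/\delta_x)$, however small $\lambda$ is. An edge with large $\kappa_e$ acts in the same way. The depth of these traps is measured by
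\[X=\log^+(1/\delta)+\log^+\kappa,\]
and the problem is to find the laws of $X$ for which $\lambda_c>0$.

This question goes back to the early 1990s. \citet{klein} proved by a multiscale analysis that there is an extinction phase if $\EE X^\beta<\infty$ for some $\beta>\beta(d)$, where $\beta(d)$ is an explicit exponent of order $d^2$. In the other direction, \citet{andjel} showed for $d\geq2$ that survival is possible with an arbitrarily small logarithmic moment of order $d-\varepsilon$ of the infection rates. \citet{akn} obtained results of the same kind for a related percolation model. As far as we know, the range between $d$ and $\beta(d)$ has remained open.

More is known when $d=1$. \citet{ligg91} proved extinction when $\EE\log(\lambda\kappa/\delta)<0$. \citet{ligg92} proved survival under a condition on the first moment of a ratio of the rates. Under the corresponding logarithmic condition he obtained survival for periodic environments, and unboundedness of the right edge for random ones. \citet{bds} showed that survival can occur without linear growth. For constant $\kappa$ and bounded $\delta$, \citet{nv} proved that $\lambda_c=0$ if $u\,\PP(X>u)\to\infty$, which leaves out many laws with $\EE X=\infty$.

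Our first result solves the problem for $d\geq2$, with no assumption on the laws of $\delta$ and $\kappa$. For a nonnegative random variable $Y$ put
\begin{equation}\label{eq:norm}
\|Y\|=\left(\int_0^\infty\big(u^d\,\PP(Y>u)\big)^{2/(d+1)}\,\frac{du}{u}\right)^{(d+1)/(2d)}\in[0,\infty].
\end{equation}
Up to normalization, this is the quasi-norm of the Lorentz space $L^{d,\,2d/(d+1)}$.

\begin{teo}\label{thm:main}
Let $d\geq2$. Then $\lambda_c>0$ if and only if $\|X\|<\infty$. More precisely, there are constants $c,C\in(0,\infty)$, depending only on $d$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\lambda_c\geq(2d)^{-2}\exp(-C\|X\|)$.
\item If $M\geq1$ is large enough that $\PP(\delta>M)+\PP(\kappa<1/M)\leq c$, then $\lambda_c\leq CM^2\exp(-c\|X\|)$.
\end{enumerate}
\end{teo}

\begin{rem}
If $\EE X^\beta<\infty$ for some $\beta>d$ then $\|X\|<\infty$, so Klein's exponent can be lowered to $d$. The endpoint is not included. If $\PP(X>u)$ is of order $u^{-d}(\log u)^{-a}$, then $\EE X^d<\infty$ as soon as $a>1$, whereas $\lambda_c>0$ if and only if $a>(d+1)/2$.
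\end{rem}

When $d=1$ we have $\|X\|=\EE X$. On the line the infection cannot go around an unfavorable site or edge, so the variable $X^-=\log^+\delta+\log^+(1/\kappa)$ also matters. Our second result says that Liggett's condition for extinction is sharp up to a universal factor.

\begin{teo}\label{thm:line}
Let $d=1$. Suppose that at least one of $X$ and $X^-$ has finite mean, and let $m=\EE\log(\delta/\kappa)\in[-\infty,\infty]$. Then
\[e^{m}\leq\lambda_c\leq2^{80}e^{m}.\]
In particular, if $\EE X^-<\infty$, then $\lambda_c>0$ if and only if $\EE X<\infty$.
\end{teo}

Our approach to survival has features in common with that of \citet{remenik}, who carried the block construction of \citet{bg} over to a dynamic random environment. He uses two block conditions, one for the top of a space-time box and one for its side, stated so that they remain valid when the process is restarted without any favorable information about its past. Attractiveness, duality and positive correlations then allow them to be iterated. We use a pair of conditions of this kind and the same three tools. A static environment is never forgotten, however, and no single box is suitable everywhere. We therefore fit the boxes to the environment along a path and merge or remove them one at a time, showing that the block conditions are reproduced at the cost of a constant factor. As a result, the depths of the traps on a path add up (Theorem \ref{thm:block}).

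For extinction we enclose the infection in a randomly evolving tree which is reversible, and whose weights can therefore be computed. Both halves of Theorem \ref{thm:main} then become questions about greedy lattice animals and paths, that is, about the largest total depth that a connected set of $n$ sites can collect. Linear growth in $n$ was proved by \citet{cggk} under a condition slightly stronger than $\EE X^d<\infty$, and by \citet{martin} when $\int_0^\infty\PP(X>u)^{1/d}du<\infty$. \citet{ggn} showed that a second moment is not enough in the plane. We prove the two matching bounds that we need, in terms of $\|X\|$ (Propositions \ref{prop:animals} and \ref{prop:path}).

Several ingredients have precedents. On trees, reversible processes in which only leaves recover were studied by \citet{puha}, and suppression of recoveries was used to prove extinction by \citet{bnns}. The order in which we merge and remove blocks is the decimation rule of \citet{mdh}, which \citet{hiv} applied nonrigorously to the contact process. A multiplicative bound for extinction times, with polynomial losses, appears in \citet{sv}, and additive merging of traps in \citet{ms}. Estimate \eqref{eq:energy} is an elementary case of the square function bound of \citet{jones}. The multiscale path in Lemma \ref{lem:graph} follows the idea of \citet{ggn}.

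Section \ref{sec:prelim} fixes the notation and recalls the basic tools. Part (a) of Theorem \ref{thm:main} is proved in Section \ref{sec:ext}. Section \ref{sec:block} contains the block construction and the proof of Theorem \ref{thm:line}, and Section \ref{sec:surv} the proof of part (b) of Theorem \ref{thm:main}. Throughout, $c$ and $C$ are positive constants which depend only on $d$ and may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphical representation and monotonicity}

Consider a locally finite graph with positive recovery rates $\delta_x$ and positive infection rates $\lambda_e$. In our model $\lambda_e=\lambda\kappa_e$. Put recovery marks on the time line of $x$ according to a Poisson process of rate $\delta_x$. For each edge $e=\{x,y\}$ draw arrows from $x$ to $y$, and from $y$ to $x$, according to Poisson processes of rate $\lambda_e$. All these processes are independent.

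An \emph{active path} moves forward in time, makes finitely many jumps in each bounded time interval, jumps only along arrows, and avoids the recovery marks. The sites infected at time $t$ are those reached at that time by active paths from the initial set; see Section I.1 of \citet{ligg99}. The process is attractive, that is, increasing in its initial set. It is also increasing in the infection rates and decreasing in the recovery rates, and survival on a subgraph implies survival on the graph.

For a finite set $S$ consisting of vertices and edges we write
\begin{equation}\label{eq:rho}
\rho(S)=\prod_{e\in S}\lambda_e\Big/\prod_{x\in S}\delta_x .
\end{equation}

\subsection{Duality and positive correlations}

Reversing both time and the direction of the arrows preserves the law of the graphical representation and maps active paths to active paths. This is the self-duality of the process.

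An event is \emph{increasing} if it is preserved by adding arrows and by deleting recovery marks. Increasing events are positively correlated, by the Harris--FKG inequality for Poisson processes (Theorem 20.4 in \citet{lp}).

\subsection{Quantiles}

Let $d\geq2$ and introduce the conjugate exponents
\[r=\frac{2d}{d+1},\qquad r'=\frac{2d}{d-1}.\]
For a nonnegative random variable $Y$ let $Q(p)=\inf\{u\geq0:\PP(Y>u)\leq p\}$. The function $Q$ is nonincreasing, and after enlarging the probability space we can write $Y=Q(U)$ with $U$ uniform on $(0,1)$. Define
\[b_j=2^{-j}Q(2^{-dj}),\qquad j\geq0.\]
Since $Q(p)>u$ if and only if $p<\PP(Y>u)$,
\[\sum_jb_j^r=\int_0^\infty ru^{r-1}\sum_{j\geq0:\ 2^{-dj}<\PP(Y>u)}2^{-jr}\,du.\]
The inner sum is within constant factors of $\PP(Y>u)^{r/d}$. Comparing with \eqref{eq:norm} we get
\begin{equation}\label{eq:bj}
c\|Y\|\leq\Big(\sum_jb_j^r\Big)^{1/r}\leq C\|Y\|.
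\end{equation}

\section{Extinction}\label{sec:ext}

We begin with a bound which holds on any graph and in any environment. For a finite subtree $\Gamma$ of the graph, let $|\Gamma|$ be its number of vertices and $\partial\Gamma$ the set of edges with exactly one endpoint in $\Gamma$.

\begin{prop}\label{prop:tree}
For every vertex $o$ and every $n\geq1$, the probability that the process started from $\{o\}$ has infected sites at all times is at most
\[\sum_{\Gamma\ni o,\ |\Gamma|=n}\ \sum_{e\in\partial\Gamma}\rho(\Gamma)\lambda_e,\]
where the first sum runs over subtrees.
\end{prop}

\begin{proof}
We build from the graphical representation a tree $\Gamma_t$ rooted at $o$, starting with $\Gamma_0=\{o\}$. At an arrow from $x\in\Gamma_t$ to $y\notin\Gamma_t$ we attach $y$ as a child of $x$. At a recovery mark on a vertex without children we delete that vertex and the edge to its parent; if the vertex is $o$, the tree becomes empty. All other arrows and marks are ignored. We stop when the tree is empty or has $n+1$ vertices, which happens almost surely because the state space is finite.

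Until then every active path from $(o,0)$ stays in the tree, since the head of an arrow leaving the tree is added to it and vertices are deleted only at recovery marks. It is therefore enough to bound the probability that the tree reaches $n+1$ vertices.

If $\Gamma'$ is obtained from $\Gamma$ by attaching $y$ through the edge $e$, then $\rho(\Gamma)\lambda_e=\rho(\Gamma')\delta_y$. So the jump chain of $\Gamma_t$ is the random walk on the network in which $\Gamma$ and $\Gamma'$ are joined by the conductance $\rho(\Gamma)\lambda_e$, and $\{o\}$ is joined to $\emptyset$ by the conductance $\rho(\{o\})\delta_o=1$. Let $\mathcal C$ be the effective conductance between $\{o\}$ and the set of trees with $n+1$ vertices. The only neighbor of $\emptyset$ is $\{o\}$, so the probability in question is $\mathcal C/(1+\mathcal C)$. Finally, $\mathcal C$ is at most the total conductance of the cutset joining trees with $n$ vertices to trees with $n+1$ vertices.
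\end{proof}

To use this bound we need to control the weight of the heaviest tree.

\begin{prop}\label{prop:animals}
Let $d\geq2$ and let $(Y_x)_{x\in\zz^d}$ be independent copies of a nonnegative variable $Y$. Let $G_n$ be the maximum of $\sum_{x\in S}Y_x$ over connected sets $S$ of $n$ sites containing the origin. Then for every $n\geq1$,
\[\PP\big(G_n\leq C\|Y\|\,n\big)\geq\tfrac12.\]
\end{prop}

The reason is that a curve can collect many rare sites only by bending towards them, and the amounts of bending at the different scales are square summable. The next two lemmas make this precise.

Choose $N=2^K$ with $2n\leq N<4n$. A \emph{tour} is a 1-Lipschitz function $f:[0,N]\to\rr^d$ with $f(0)=f(N)=0$ which maps integers to $\zz^d$ and is affine between consecutive integers. Going around a spanning tree shows that each set $S$ in the proposition is contained in the image of a tour.

Below, $I$ ranges over the dyadic subintervals of $[0,N]$ of length $|I|\geq1$. Let $f_I$ be the affine function which agrees with $f$ at the endpoints of $I$, and let $D_I=\sup_I|f-f_I|$. Note that $D_I\leq|I|$. For $0\leq j\leq K$ define
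\[w_j(\ell)=\big(2^{dj}/\ell\big)^{1/(d-1)},\qquad H_j(f)=\sum_I\log\left(1+\frac{D_I^2}{w_j(|I|)^2}\right).\]
A tube of length $\ell$ and width $w_j(\ell)$ has volume of order $2^{dj}$.

\begin{lem}\label{lem:bend}
Every tour satisfies $\sum_{j=0}^K\big(2^jH_j(f)/N\big)^{r'}\leq C$.
\end{lem}

\begin{proof}
Let $\psi_I$ be the tent function which vanishes outside $I$ and equals 1 at its midpoint, and let $v_I$ be the value of $f-f_I$ at that midpoint. Then $f=\sum_Iv_I\psi_I$, and $f-f_I=\sum_{I'\subseteq I}v_{I'}\psi_{I'}$ on $I$. The derivatives $\psi_I'$ are orthogonal, so
\[\sum_I\frac{4|v_I|^2}{|I|}=\int_0^N|f'|^2\leq N.\]
Now $D_I\leq\sum_{i\geq0}\max\{|v_{I'}|:I'\subseteq I,\ |I'|=2^{-i}|I|\}$. By the Cauchy--Schwarz inequality with weights $2^{-i/2}$,
\[\frac{D_I^2}{|I|}\leq C\sum_{i\geq0}2^{-i/2}\sum_{I'\subseteq I,\ |I'|=2^{-i}|I|}\frac{|v_{I'}|^2}{|I'|}.\]
Summing over $I$ gives
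\begin{equation}\label{eq:energy}
\sum_ka_k^{r'}\leq C,\qquad\text{where}\quad a_k=\bigg(\frac1N\sum_{|I|=2^k}\frac{D_I^2}{|I|}\bigg)^{1/r'}.
\end{equation}

We have $w_j(2^k)^2=2^{2k}2^{r'(j-k)}$. Hence the average of $D_I^2/w_j(|I|)^2$ over the $N2^{-k}$ intervals of length $2^k$ is $(a_k2^{k-j})^{r'}$. By concavity of the logarithm,
\[\frac{2^jH_j(f)}{N}\leq\sum_{k:\,a_k>0}a_k\,g(a_k2^{k-j}),\qquad g(y)=\frac{\log(1+y^{r'})}{y}\leq C\min\{y^{1/2},y^{-1/2}\}.\]
For $i\in\zz$ let $A_i$ be the sum of the $a_k$ over those $k$ with $2^i\leq a_k2^k<2^{i+1}$. If there are such $k$ and $k_0$ is the smallest, then $A_i\leq\sum_{k\geq k_0}2^{i+1-k}\leq4a_{k_0}$. So $\sum_iA_i^{r'}\leq C$ by \eqref{eq:energy}. Since $2^jH_j(f)/N\leq C\sum_iA_i2^{-|i-j|/2}$, the lemma follows from Young's convolution inequality.
\end{proof}

Write $Y_x=Q(U_x)$ with independent uniform variables $U_x$. Let $N_j(f)$ be the number of sites $x$ in the image of $f$ with $U_x\leq2^{-dj}$.

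\begin{lem}\label{lem:count}
With probability at least $3/4$, every tour $f$ satisfies
\[N_j(f)\leq C\big(H_j(f)+N2^{-dj}+K-j+1\big)\qquad\text{for all }0\leq j\leq K.\]
\end{lem}

\begin{proof}
Fix $j$ and write $w_I=w_j(|I|)$. Given a tour, start from $[0,N]$ and proceed recursively: \emph{split} an interval $I$ into its two halves if $|I|>2^{dj}$ or $D_I>w_I$, and otherwise call it a \emph{leaf}. An interval with $|I|\leq2^j$ is never split, because then $D_I\leq|I|\leq w_I$. Thus each leaf satisfies $2^j\leq|I|\leq2^{dj}$, which means that $1\leq w_I\leq|I|$.

For each split interval let $z_I\in\zz^d$ be a nearest lattice point to $v_I/w_I$. The \emph{record} $R$ of the tour consists of the binary tree of intervals together with the labels $z_I$. Put
\[\Lambda(R)=\sum_{I\text{ split}}\big(1+\log(1+|z_I|)\big).\]
We have $|z_I|\leq D_I/w_I+\sqrt d$. At most $N2^{-dj}$ intervals are longer than $2^{dj}$, and all other split intervals have $D_I>w_I$. Therefore
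\begin{equation}\label{eq:record}
\Lambda(R)\leq C\big(H_j(f)+N2^{-dj}\big).
\end{equation}

The record determines the function $\tilde f=\sum_{I\text{ split}}w_Iz_I\psi_I$. On a leaf $I$ this function is affine, and
\[|f-\tilde f|\leq D_I+\sqrt d\sum_{I'\supsetneq I}w_{I'}\leq Cw_I,\]
because $w_j(2\ell)=2^{-1/(d-1)}w_j(\ell)$. So $f(I)$ lies within distance $Cw_I$ of the segment $\tilde f(I)$, whose length is at most $C|I|$. This neighborhood contains at most $C|I|w_I^{d-1}=C2^{dj}$ sites. There are at most $\Lambda(R)+1$ leaves, so all the tours with record $R$ together visit at most $C2^{dj}(\Lambda(R)+1)$ sites. If $N(R)$ is the number of these sites with $U_x\leq2^{-dj}$, then $N(R)$ is binomial and
\[\EE e^{N(R)}\leq e^{C(\Lambda(R)+1)}.\]

There are at most $4^i$ binary trees with $i$ internal nodes. If $C'$ is so large that $\sum_{z\in\zz^d}e^{-C'}(1+|z|)^{-C'}\leq1/8$, it follows that $\sum_Re^{-C'\Lambda(R)}\leq2$. Hence, for a suitable constant $C''$,
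\[\EE\sum_R\exp\big(N(R)-C''(\Lambda(R)+1)\big)\leq1.\]
By Markov's inequality, outside an event of probability at most $e^{-(K-j+3)}$ every record satisfies $N(R)\leq C''(\Lambda(R)+1)+K-j+3$. These probabilities add up over $j$ to less than $1/4$, and \eqref{eq:record} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:animals}]
On the event of Lemma \ref{lem:count}, Lemma \ref{lem:bend} and the assumption $d\geq2$ give $\sum_j(2^jN_j(f)/N)^{r'}\leq C$ for every tour. Tours stay in a box with at most $(2N)^d$ sites. With probability at least $1-2^{-d}\geq3/4$, no site of that box has $U_x\leq2^{-d(K+2)}$.

Suppose that both events occur. For a site $x$ on a tour, let $j\leq K$ be the largest index with $U_x\leq2^{-dj}$. Then $U_x>2^{-d(j+2)}$, so $Y_x\leq2^{j+2}b_{j+2}$. By H\"older's inequality and \eqref{eq:bj}, the total weight of the sites on the tour is at most
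\[4\sum_{j=0}^Kb_{j+2}\,2^jN_j(f)\leq CN\Big(\sum_jb_j^r\Big)^{1/r}\leq C\|Y\|\,n.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (a)]
We may assume that $\|X\|<\infty$. Let $e_1,\dots,e_d$ be the coordinate vectors and put
\[Y_x=\log^+(1/\delta_x)+\sum_{i=1}^d\log^+\kappa_{x,x+e_i}.\]
These variables are i.i.d. Since $\PP(Y_0>u)\leq d\,\PP(X>u/d)$, we have $\|Y_0\|\leq C\|X\|$.

A subtree with $n$ edges containing the origin is determined by a walk of $2n$ steps, so the sum in Proposition \ref{prop:tree} has at most $n(2d)^{2n}$ terms. Each term is at most $\lambda^n\exp(G_{n+1})$. By Proposition \ref{prop:animals}, with probability at least $1/2$ we have $G_{n+1}\leq C\|X\|(n+1)$ for infinitely many $n$. On this event the process dies out if $(2d)^2\lambda<\exp(-C\|X\|)$. Since survival has probability 0 or 1, it then dies out almost surely.
\end{proof}

\section{Block construction}\label{sec:block}

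In this section the graph is $\zz$, and until the proof of Theorem \ref{thm:line} the rates $\delta_x$ and $\lambda_e$ are arbitrary positive numbers. In \eqref{eq:rho}, a closed interval $[a,b]$ stands for all its vertices and edges. The open interval $(a,b)$ stands for the same set with the vertices $a$ and $b$ removed.

Let $I=[a,b]$. We say that the block $I\times[s,t]$ is \emph{crossed} if it contains an active path from $I\times\{s\}$ to $I\times\{t\}$, and we call such a path a \emph{crossing}. A \emph{rightward traversal} is an active path in the block from $\{a\}\times[s,t]$ to $\{b\}\times[s,t]$, and leftward traversals are defined in the same way. By duality the two kinds exist with the same probability. The block is \emph{linked} if it has both. When $a=b$ every block is linked. Define
\begin{align*}
\tau(I)&=\sup\big\{t\geq0:\ \pp(I\times[0,t]\text{ is crossed})\geq1/2\big\},\\
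h(I)&=\inf\big\{t\geq0:\ \pp(I\times[0,t]\text{ has a rightward traversal})\geq7/8\big\}.
\end{align*}
Both are finite, and a block of height at least $h(I)$ is linked with probability at least $3/4$. Our goal is the following pair of estimates.

\begin{teosec}\label{thm:block}
Let $W$ be an interval with $n\geq2$ sites. Then
\[\tau(W)\geq2^{-40n}\rho(W)\qquad\text{and}\qquad h(W)\leq2^{40n}\max_{a,b\in W,\ a<b}\frac1{\rho((a,b))}.\]
\end{teosec}

Almost surely no two arrows occur at the same time, so two active paths on $\zz$ cannot change order without meeting. In particular, a traversal of a block meets every crossing of that block. We also have the following consequence.

\begin{lem}\label{lem:glue}
If $\pi$ and $\pi'$ are crossings of a linked block, then the block contains an active path from the starting point of $\pi$ to the endpoint of $\pi'$.
\end{lem}

\begin{proof}
This is clear if the two crossings meet. Otherwise we may assume that $\pi$ stays to the left of $\pi'$. A rightward traversal then meets $\pi$, and at a later time meets $\pi'$.
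\end{proof}

We now formulate the block conditions. Given $\theta>0$, a \emph{$\theta$-fault} for $I$ is a time interval of positive length, with endpoints in $\theta\zz$, over which $I$ is not crossed and which is minimal with these properties. Let $p_n(I,\theta)$ be the probability that $[0,n\theta]$ is a $\theta$-fault for $I$. We say that $I$ satisfies the conditions $\mathrm{BC}(\theta,T)$ if
\begin{equation}\tag{BC1}\label{BC1}
\sum_{n\geq1}2^np_n(I,\theta)\leq\theta/T
\end{equation}
and
\begin{equation}\tag{BC2}\label{BC2}
h(I)\leq\theta.
\end{equation}
The first condition says that the infection reaches the top of a block of height much smaller than $T$, and that failures are localized in time. The second says that it passes from side to side within time $\theta$. A union bound over the position of a fault shows that \eqref{BC1} implies
\begin{equation}\label{eq:top}
\pp(I\times[0,t]\text{ is not crossed})\leq t/T\qquad\text{for }t\geq\theta.
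\end{equation}

The next lemma merges two intervals. The idea is that, if they exchange the infection quickly, it is lost only when both fail at nearly the same time.

\begin{lem}\label{lem:merge}
Let $I$ and $J$ be disjoint subintervals of an interval $W$, satisfying $\mathrm{BC}(\theta_I,T_I)$ and $\mathrm{BC}(\theta_J,T_J)$. Let $\theta\geq h(W)$ be a positive integer multiple of both $2\theta_I$ and $2\theta_J$. Then $W$ satisfies $\mathrm{BC}(\theta,\,2^{-15}T_IT_J/\theta)$.
\end{lem}

\begin{proof}
Write $\theta=k\theta_I$ with $k\geq2$. A $\theta$-fault $[0,n\theta]$ for $I$ contains a $\theta_I$-fault $[i\theta_I,(i+l)\theta_I]$. Minimality forces $0\leq i<k$ and $n=\lceil(i+l)/k\rceil$, so $n\leq2+l/2$. Therefore
\begin{equation}\label{eq:rescale}
\sum_n4^np_n(I,\theta)\leq16k\sum_l2^lp_l(I,\theta_I)\leq16\,\theta/T_I.
\end{equation}
The same bound holds for $J$.

Now let $[0,n\theta]$ be a $\theta$-fault for $W$. For $2\leq l\leq n-1$, both $W\times[0,l\theta]$ and $W\times[(l-1)\theta,n\theta]$ are crossed. By Lemma \ref{lem:glue}, the cell $W\times[(l-1)\theta,l\theta]$ is therefore not linked. Moreover, neither $I$ nor $J$ is crossed over $[0,n\theta]$. So this time interval contains a $\theta$-fault for $I$ and one for $J$, say of lengths $i\theta$ and $j\theta$.

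Given $i$ and $j$, there are at most $n^2$ choices for the positions of the two faults. For each choice, at least $n-2-i-j$ of the above cells lie outside both faults. The two fault events and the events that these cells are not linked depend on disjoint parts of the graphical representation. Each cell fails to be linked with probability at most $1/4$, so
\[p_n(W,\theta)\leq\sum_{i,j\geq1}n^2\,4^{2+i+j-n}\,p_i(I,\theta)\,p_j(J,\theta).\]
Using $\sum_nn^22^{-n}=6$ and \eqref{eq:rescale} we conclude that
\[\sum_n2^np_n(W,\theta)\leq96\cdot256\,\frac{\theta^2}{T_IT_J}\leq2^{15}\frac{\theta^2}{T_IT_J}.\qedhere\]
\end{proof}

The second lemma concerns an interval $I$ which serves as a relay. We restart the process once the infection is well established in $I$.

\begin{lem}\label{lem:relay}
Let $x\leq a\leq b\leq y$ and $I=[a,b]$. Suppose that $I$ satisfies $\mathrm{BC}(\theta,T)$, and that $h([x,b])\leq t_1$ and $h([a,y])\leq t_2$. If $\theta\leq s\leq\min\{t_1,t_2,T/16\}$, then
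\[h([x,y])\leq2^{10}\,t_1t_2/s.\]
\end{lem}

\begin{proof}
By duality we may reflect the picture, so assume that $t_2\leq t_1$. Let $\mathcal F_u$ be the $\sigma$-algebra generated by the graphical representation up to time $u$. Let $\xi_u$ be the set of sites reached at time $u$ by active paths in $[x,y]$ starting from $\{x\}\times[0,u]$. For a set $A$ of sites, let $q(A)$ be the probability that $I\times[0,2s]$ has a crossing starting from $A\cap I$.

We first show that
\begin{equation}\label{eq:established}
\pp\big(q(\xi_{ks})\geq1/2\text{ for some integer }0\leq k\leq t_1/s+2\big)\geq7/64.
\end{equation}
Let $E_k$ be the event that, for some $u\in[ks,(k+1)s]$, we have $a\in\xi_u$ and there is an active path inside $I$ from $(a,u)$ which either reaches $b$ by time $(k+2)s$ or lasts until that time. If $[x,b]\times[0,t_1]$ has a rightward traversal, then by looking at its last visit to $a$ we see that $E_k$ occurs for some $k\leq t_1/s$.

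Let $\zeta_k$ be the set of sites at which crossings of $I\times[ks,(k+2)s]$ end. Let $E_k'$ be the event that $q(\zeta_k)\geq1/2$ and $I\times[(k+1)s,(k+2)s]$ is linked. The mean of $q(\zeta_k)$ is the probability that $I\times[0,4s]$ is crossed, which is at least $3/4$ by \eqref{eq:top}. Hence $\pp(q(\zeta_k)\geq1/2)\geq1/2$ and $\pp(E_k')\geq1/4$.

On $E_k\cap E_k'$ we have $\zeta_k\subseteq\xi_{(k+2)s}$. Indeed, if the path in the definition of $E_k$ reaches $b$, it meets every crossing of $I\times[ks,(k+2)s]$. If it does not, it crosses the linked block and Lemma \ref{lem:glue} applies.

Given $\mathcal F_{ks}$, both $E_k$ and $E_k'$ are increasing, and $E_k'$ is independent of $\mathcal F_{ks}$. So positive correlations give
\[\pp(E_k\cap E_k'\mid\mathcal F_{ks})\geq\tfrac14\,\pp(E_k\mid\mathcal F_{ks}).\]
Choose a parity such that, with probability at least $7/16$, $E_k$ occurs for some $k\leq t_1/s$ of that parity. Let $k^*$ be the first index of that parity for which $E_k$ occurs. For $k$ of that parity the event $\{k^*\geq k\}$ belongs to $\mathcal F_{ks}$, and therefore $\pp(k^*=k,\,E_k')\geq\frac14\pp(k^*=k)$. Summing over $k\leq t_1/s$ proves \eqref{eq:established}.

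Let $\varsigma$ be the first time in $s\zz$ at which $q(\xi_\varsigma)\geq1/2$. Given $\mathcal F_\varsigma$, consider the following increasing events:
\begin{enumerate}[label=(\roman*)]
\item $I\times[\varsigma,\varsigma+2s]$ has a crossing starting from $\xi_\varsigma\cap I$;
\item $I\times[\varsigma+s,\varsigma+2s]$ is linked;
\item $[a,y]\times[\varsigma,\varsigma+t_2]$ has a rightward traversal which starts by time $\varsigma+s$.
\end{enumerate}
The first two have probabilities at least $1/2$ and $3/4$. By a union bound over starting times and invariance under time shifts, the third has probability at least $(7/8)/\lceil t_2/s\rceil\geq7s/(16t_2)$.

The traversal in (iii) stays in $I$ until it first reaches $b$. If it reaches $b$ by time $\varsigma+2s$, it meets the crossing in (i). If not, we can pass from that crossing to the traversal by (ii) and Lemma \ref{lem:glue}. In both cases $y$ is reached from $x$. Since $t_1+2s+t_2\leq4t_1$, positive correlations and \eqref{eq:established} show that $[x,y]\times[0,4t_1]$ has a rightward traversal with probability at least
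\[\frac7{64}\cdot\frac12\cdot\frac34\cdot\frac{7s}{16t_2}\geq\frac s{64t_2}.\]
The probability of failing in $\lceil192t_2/s\rceil$ consecutive blocks of this height is at most $e^{-3}<1/8$, and their total height is less than $2^{10}t_1t_2/s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
A \emph{chain} consists of disjoint subintervals $I_1,\dots,I_l$ of $W$, listed from left to right, and positive numbers $\theta_j,T_j$ $(1\leq j\leq l)$ and $t_j$ $(1\leq j<l)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\theta_j$ is an integer power of 2, and $I_j$ satisfies $\mathrm{BC}(\theta_j,T_j)$;
\item $h(V_j)\leq t_j$, where $V_j$ is the smallest interval containing $I_j$ and $I_{j+1}$;
\item $\theta_j\leq\min\{t_{j-1},t_j,T_j/16\}$, with the convention $t_0=t_l=\infty$.
\end{enumerate}
We start from the chain of single sites, with $T=1/(2\delta_x)$ for the site $x$, with $t=3/\lambda_e$ for the edge $e$, and with all the $\theta_j$ small. Condition \eqref{BC1} holds because a single site has $p_1\leq\delta_x\theta$ and $p_k=0$ for $k\geq2$. As long as $l\geq2$, we look at the smallest of the numbers
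\[T_1,\dots,T_l,\quad2^{12}t_1,\dots,2^{12}t_{l-1}\]
and reduce $l$ by one, as follows.

\emph{Case 1: the smallest is $2^{12}t_j$.} Replace $I_j$ and $I_{j+1}$ by $V_j$. Take for $\theta$ the power of 2 in $[2t_j,4t_j)$, and put $T=2^{-17}T_jT_{j+1}/t_j$. Property (i) follows from Lemma \ref{lem:merge}. Multiply $t_{j-1}$ and $t_{j+1}$, when they are finite, by $2^{10}$. Property (ii) then follows from Lemma \ref{lem:relay} with $s=t_j$, applied with $I=I_j$ and with $I=I_{j+1}$. Property (iii) holds because $T\geq2^7t_j$ and the new neighboring values of $t$ are at least $2^{10}t_j$.

\emph{Case 2: the smallest is $T_j$, with $1<j<l$.} Remove $I_j$, and replace $t_{j-1}$ and $t_j$ by $t=2^{22}t_{j-1}t_j/T_j$. The number $s=\min\{t_{j-1},t_j,T_j/16\}$ is at least $\theta_j$ and at least $2^{-12}T_j$, so (ii) follows from Lemma \ref{lem:relay}. Since $t\geq\max\{t_{j-1},t_j\}$, property (iii) is preserved.

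\emph{Case 3: the smallest is $T_1$ or $T_l$.} Remove that interval and the adjacent value of $t$.

The quantity $\prod_jT_j/\prod_jt_j$ is initially $2^{-n}3^{-(n-1)}\rho(W)$, and each step multiplies it by at least $2^{-37}$. After $n-1$ steps we are left with one interval, which satisfies $\mathrm{BC}(\theta,T)$ with $T\geq2^{1-40n}\rho(W)$ and $\theta\leq T/16$. By \eqref{eq:top} we have $\tau(W)\geq T/2$, which is the first estimate.

For the second estimate, let $O_j$ be the open interval from the right endpoint of $I_j$ to the left endpoint of $I_{j+1}$. Call the numbers $\rho(I_j)/T_j$ and $t_j\rho(O_j)$ the \emph{losses} of the chain. Initially they equal 2 and 3. Since $\rho$ is multiplicative over disjoint unions, Case 1 replaces three losses by $2^{17}$ times their product and multiplies at most two others by $2^{10}$. Case 2 replaces three losses by $2^{22}$ times their product, and Case 3 discards two losses. So all losses remain at least 1 and their product remains at most $2^{40n}$. Consequently, at every stage,
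\[T_j\geq2^{-40n}\rho(I_j)\qquad\text{and}\qquad t_j\leq2^{40n}/\rho(O_j).\]

Neither $h(W)$ nor the weights of open subintervals of $W$ depend on the recovery rates at the two endpoints of $W$. By the last display, we may take these two rates so small that Case 3 never occurs. When the chain is down to two intervals we then have $V_1=W$, so $h(W)\leq t_1\leq2^{40n}/\rho(O_1)$.
\end{proof}

The theorem yields a deterministic criterion for survival.

\begin{cor}\label{cor:ray}
The contact process on $\{0,1,2,\dots\}$ survives if
\[\limsup_{n\to\infty}\ \max_{0\leq a<b\leq n+1}\big[\rho([0,n])\,\rho((a,b))\big]^{-1/n}<2^{-80}.\]
\end{cor}

\begin{proof}
Let $W_n=[0,n]$. By Theorem \ref{thm:block}, the ratio $h(W_{n+1})/\tau(W_n)$ decays exponentially. The probability $v(t)$ that $W_n\times[0,t]$ is crossed satisfies $v(kt)\leq v(t)^k$. Taking $k=\lfloor\tau(W_n)/t\rfloor$ when $t\leq\tau(W_n)$, we find that
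\[1-v(t)\leq2t/\tau(W_n)\qquad\text{for all }t>0.\]

Put $u_1=0$ and $u_{n+1}=u_n+nh(W_{n+1})$. The sequence $h(W_n)$, $n\geq1$, is positive and nondecreasing, so $u_n\to\infty$. The block $W_{n+1}\times[u_n,u_{n+1}]$ fails to be linked with probability at most $2\cdot8^{-n}$. The block $W_n\times[u_{n-1},u_{n+1}]$ fails to be crossed with probability at most $4nh(W_{n+1})/\tau(W_n)$. These bounds are summable, so for large $n_0$ there is positive probability that no failure occurs for any $n\geq n_0$. On that event Lemma \ref{lem:glue} joins the successive crossings into an active path which continues forever.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Suppose first that $X$ and $X^-$ are both integrable. By the strong law of large numbers, almost surely
\[\log\rho(S)=(b-a)(\log\lambda-m)+o(n),\]
uniformly over intervals $S\subseteq[-n-1,n+1]$ with endpoints $a\leq b$, each of which may be included or not. If $\lambda<e^m$, the bound in Proposition \ref{prop:tree} consists of $2n$ exponentially small terms, so the process dies out. If $\lambda>2^{80}e^m$, the hypothesis of Corollary \ref{cor:ray} holds and the process survives.

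If $m=\infty$, apply the lower bound to the rates $\delta\wedge M$ and $\kappa\vee M^{-1}$. If $m=-\infty$, apply the upper bound to $\delta\vee M^{-1}$ and $\kappa\wedge M$. In both cases the result follows from monotonicity by letting $M\to\infty$.
\end{proof}

\section{Survival}\label{sec:surv}

We return to $d\geq2$. In view of Corollary \ref{cor:ray}, it is enough to find one infinite path whose traps have large average depth.

\begin{prop}\label{prop:path}
There is a constant $c_0>0$, depending only on $d$, with the following property. Suppose that $M\geq1$ satisfies $\PP(\delta>M)+\PP(\kappa<1/M)\leq c_0$, and let $A$ be a finite number with $0\leq A\leq c_0\|X\|$. Then almost surely there is a self-avoiding path $x_0,x_1,\dots$ such that $\delta_{x_k}\leq M$ and $\kappa_{x_kx_{k+1}}\geq1/M$ for all $k$, and
\[\liminf_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\Big(\log^+(1/\delta_{x_k})+\log^+\kappa_{x_kx_{k+1}}\Big)\geq A.\]
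\end{prop}

The path will follow the graph of a Lipschitz function, which we construct first. We write sites as $z=(z_1,z_\perp)\in\zz\times\zz^{d-1}$.

\begin{lem}\label{lem:graph}
Let $Y_z=Q(U_z)$, $z\in\zz^d$, be independent copies of a nonnegative variable $Y$, and let $B$ be a finite number with $0\leq B\leq\|Y\|$. There are an integer $L\geq1$, a random function $\varphi:[0,L]\to\rr^{d-1}$ and a random set $Z$ of sites of the form $(i,\varphi(i))$ with $0<i<L$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\varphi$ is 2-Lipschitz and $\varphi(0)=\varphi(L)=0$;
\item $\varphi$ and $Z$ are determined by the variables $U_z\wedge\frac12$ with $0<z_1<L$, and $U_z<\frac12$ for all $z\in Z$;
\item $\EE\sum_{z\in Z}Y_z\geq cBL$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $B>0$. Fix $j_1=j_1(d)$ with $2^{j_1/2}\geq32\sqrt d$. For $j<j_1$ we have $b_j\leq2^{j_1}b_{j_1}$, so by \eqref{eq:bj} there is a finite $j_2$ such that
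\[\beta:=\Big(\sum_{j=j_1}^{j_2}b_j^r\Big)^{1/r}\geq cB.\]

We first decide how much to bend at each scale. Let $\alpha_0=1$, let $\alpha_j=(b_j/\beta)^{r/2}$ for $j_1\leq j\leq j_2$, and let $\alpha_j=0$ otherwise. Put
\[\sigma_j=\tfrac18\max_{i\geq0}\alpha_i2^{-|i-j|/2},\qquad j\geq0.\]
Then $\sum_j\sigma_j^2\leq6/64<1/8$, $\sigma_{j+1}\leq\sqrt2\,\sigma_j$ and $\sigma_j\geq2^{-j/2}/8$. Let $\ell_j$ be the smallest power of 2 which is at least $2^j\sigma_j^{-(d-1)/d}$. These properties give
\begin{equation}\label{eq:scales}
\ell_{j+8}\geq16\ell_j,\qquad\ell_j^d\sigma_j^{d-1}\geq2^{dj},\qquad\sigma_j\ell_j\geq4\sqrt d\qquad(j\geq j_1).
\end{equation}
Since $\sigma_j\geq\alpha_j/8$ and $r(d-1)/(2d)=r-1$, we have $\sum_{j=j_1}^{j_2}b_j\sigma_j^{(d-1)/d}\geq\beta/8$. Hence the intersection $\mathcal J$ of $[j_1,j_2]$ with a suitable residue class modulo 8 satisfies
\begin{equation}\label{eq:gain}
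\sum_{j\in\mathcal J}b_j\sigma_j^{(d-1)/d}\geq\beta/64.
\end{equation}

Let $L=\ell_{\max\mathcal J}$. Start with $\varphi=0$ and $Z=\emptyset$, and go through the indices $j\in\mathcal J$ in decreasing order. At stage $j$ we will add to $\varphi$, on each dyadic interval of length $\ell_j$, at most one tent function, with slope at most $\sigma_j$. So at the beginning of stage $j$ the function $\varphi$ is affine on each of these intervals. Call such an interval $I$ \emph{available} if $|\varphi'|\leq1$ on $I$ and no site already in $Z$ has its first coordinate in the interior of $I$. For each available $I$ consider the set
\[S_I=\big\{z\in\zz^d:\ z_1\text{ lies in the middle half of }I,\ |z_\perp-\varphi(z_1)|\leq\sigma_j\ell_j/4\big\}.\]
If $S_I$ contains sites with $U_z<2^{-dj}$, we add the lexicographically first of them to $Z$, and we add to $\varphi$ the function $v\psi_I$, where $v\in\rr^{d-1}$ is chosen so that the new graph passes through that site. Here $\psi_I$ is the tent of height 1 on $I$. Since $\psi_I(z_1)\geq1/2$, the slope of $v\psi_I$ is indeed at most $\sigma_j$.

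Sites selected earlier remain on the graph, and tents are added only where $|\varphi'|\leq1$. Thus (i) and (ii) hold.

To prove (iii), note that at every stage at least three quarters of the intervals are available. Indeed, the derivatives of the tents are orthogonal, so $\int_0^L|\varphi'|^2\leq L\sum_j\sigma_j^2\leq L/8$, and the slope exceeds 1 on at most one eighth of the intervals. By \eqref{eq:scales}, the number of sites selected before stage $j$ is at most $L/(15\ell_j)$.

The stages before $j$ are determined by the variables $U_z\wedge2^{-d(j+8)}$. Given these variables, the events $\{U_z<2^{-dj}\}$ are independent and each has probability at least $2^{-dj}/2$. By \eqref{eq:scales}, $|S_I|\geq c\ell_j(\sigma_j\ell_j)^{d-1}\geq c2^{dj}$. So each available interval contributes a site with conditional probability at least $c$, and that site has $Y_z\geq Q(2^{-dj})=2^jb_j$. Therefore
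\[\EE\sum_{z\in Z}Y_z\geq c\sum_{j\in\mathcal J}\frac L{\ell_j}\,2^jb_j\geq cL\sum_{j\in\mathcal J}b_j\sigma_j^{(d-1)/d},\]
and (iii) follows from \eqref{eq:gain}.
\end{proof}

It remains to go around the places where the rates are unfavorable. Two sites are \emph{$*$-adjacent} if their $\ell^\infty$ distance is 1. We will use the following fact (Lemma 2.23 in \citet{kesten}; see also \citet{timar}). Let $F\subset\zz^d$ be finite and $*$-connected. Its \emph{exterior boundary} consists of the sites outside $F$ which are $*$-adjacent to $F$ and are joined to infinity by a nearest-neighbor path avoiding $F$. Then the exterior boundary is connected in the nearest-neighbor sense.

\begin{proof}[Proof of Proposition \ref{prop:path}]
Call a site $z$ \emph{bad} if $\delta_z>M$ or $\kappa_{z,z+e_i}<1/M$ for some $i$, and \emph{good} otherwise. Sites are bad independently, with probability $\varepsilon\leq dc_0$, and any path of good sites satisfies the required bounds on $\delta$ and $\kappa$. Put
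\[Y_z=\big(\log^+(1/\delta_z)+\log^+\kappa_{z,z+e_1}\big)\mathbf 1_{\{z\text{ is good}\}}.\]
If $\varepsilon\leq1/2$, independence gives $\PP(Y_0>u)\geq\frac14\PP(X>2u)$, so $\|Y_0\|\geq c\|X\|$. Since $Y_z$ vanishes at bad sites, we can choose independent uniform variables $U_z$ so that $Y_z=Q(U_z)$ and $z$ is bad exactly when $U_z>1-\varepsilon$. Let $\mathcal G$ be the $\sigma$-algebra generated by the variables $U_z\wedge\frac12$. Given $\mathcal G$, sites are bad independently, each with probability at most $2\varepsilon$.

Let $B\leq\|Y_0\|$ be finite, and apply Lemma \ref{lem:graph} in each slab $kL\leq z_1\leq(k+1)L$, $k\in\zz$. We obtain a 2-Lipschitz function $\varphi$ on $\rr$ and a set $Z$ of sites on its graph. Let $y_i=(i,\lfloor\varphi(i)\rfloor)$, with integer parts taken coordinatewise. Let $\gamma$ be the doubly infinite path which goes from $y_i$ to $y_i+e_1$, and then to $y_{i+1}$ by a shortest route chosen according to a fixed rule. This path is $\mathcal G$-measurable and self-avoiding, and it has at most $2d$ sites in each hyperplane $\{z_1=i\}$. Every site of $Z$ is one of the $y_i$.

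Consider the sites at $\ell^\infty$ distance at most 1 from a bad site. We call their nearest-neighbor components \emph{islands}, and write $n_z$ for the size of the island containing $z$, with $n_z=0$ if there is none. There are at most $(2d)^{2k}$ connected sets of $k$ sites containing $z$, and each of them has at least $5^{-d}k$ sites at mutual $\ell^\infty$ distance at least 3. So, if $c_0$ is small enough,
\begin{equation}\label{eq:island}
\PP(n_z\geq k\mid\mathcal G)\leq(2d)^{2k}(2\cdot3^d\varepsilon)^{5^{-d}k}\leq(20d)^{-k},\qquad k\geq1.
\end{equation}
Say that an integer $i$ is \emph{clear} if no island which meets $\gamma$ contains a site with first coordinate $i$ or $i+1$. By \eqref{eq:island},
\begin{equation}\label{eq:clear}
\PP(i\text{ is not clear}\mid\mathcal G)\leq\sum_{z\in\gamma}\PP\big(n_z\geq\max\{1,|z_1-i|\}\,\big|\,\mathcal G\big)\leq\tfrac12.
\end{equation}

Let $i<i'$ be consecutive clear integers, and consider the piece of $\gamma$ from $y_i+e_1$ to $y_{i'}$. The islands which meet it lie strictly between the hyperplanes $\{z_1=i+1\}$ and $\{z_1=i'\}$. We claim that its endpoints are joined by a path of good sites contained in the union of the piece and these islands.

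To see this, follow the piece until the next site is bad, and let $F$ be the $*$-connected component of that site in the set of bad sites. The current site lies in the exterior boundary of $F$, as we see by retracing our route and continuing backwards along $\gamma$. So does the site which follows the last visit of $\gamma$ to $F$. The exterior boundary is connected, consists of good sites, and lies in the island of $F$. We can therefore pass along it from the first of these two sites to the second, and continue in the same way. This proves the claim.

Erase the loops from these paths, and join them by the edges from $y_i$ to $y_i+e_1$, for clear $i\geq0$. The paths lie in disjoint slabs, so the result is a self-avoiding path $x_0,x_1,\dots$ of good sites. It uses the edge from $z$ to $z+e_1$ for every $z\in Z$ whose first coordinate is nonnegative and clear.

The construction of $\gamma$, $Z$ and the islands commutes with translation by $Le_1$, so the ergodic theorem applies. By \eqref{eq:clear}, the clear integers have a density, which is at least $1/2$. In particular our path is infinite, and the ratio of consecutive clear integers tends to 1. Put
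\[S_i=\sum_{z\in Z,\ 0\leq z_1\leq i,\ z_1\text{ clear}}Y_z,\qquad R_i=\sum_{z\in\gamma,\ 0\leq z_1\leq i}(1+n_z).\]
The weights of the sites of $Z$ are $\mathcal G$-measurable. Hence Lemma \ref{lem:graph}, \eqref{eq:clear} and \eqref{eq:island} give
\[\liminf_{i\to\infty}S_i/i\geq cB\qquad\text{and}\qquad\limsup_{i\to\infty}R_i/i\leq4d\qquad\text{almost surely}.\]

Given $n$, let $i$ be the last clear integer for which the edge from $y_i$ to $y_i+e_1$ is among the first $n$ edges of the path, and let $i'$ be the next clear integer. Then $n\leq R_{i'}$, and the sum in the proposition is at least $S_i$. So the lower limit in the proposition is at least $cB$. Since $B$ was any finite number not exceeding $\|Y_0\|$, and $\|Y_0\|\geq c\|X\|$, the result follows once $c_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (b)]
Take $M$ and $A$ as in Proposition \ref{prop:path}, and let $\lambda=2^{81}M^2e^{-A/2}$. Restrict the process to the vertices and edges of the path given by that proposition, and identify this path with $\{0,1,2,\dots\}$. Along it we have
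\[1/\delta_x\geq M^{-1}\exp\big(\log^+(1/\delta_x)\big)\qquad\text{and}\qquad\kappa_e\geq M^{-1}\exp(\log^+\kappa_e).\]
Therefore
\[\rho([0,n])\geq M^{-1}(\lambda/M^2)^ne^{An-o(n)}=2^{81n}e^{An/2-o(n)},\]
and for $0\leq a<b\leq n+1$,
\[\rho((a,b))\geq(\lambda/M^2)^{b-a}\geq e^{-A(n+1)/2}.\]
By Corollary \ref{cor:ray} the process survives, so $\lambda_c\leq2^{81}M^2e^{-A/2}$. If $\|X\|<\infty$ we take $A=c_0\|X\|$. If $\|X\|=\infty$ we let $A\to\infty$ and obtain $\lambda_c=0$.

A suitable $M$ always exists. Together with part (a), this shows that $\lambda_c>0$ if and only if $\|X\|<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Aizenman et~al.(1993)]{akn}
M.~Aizenman, A.~Klein and C.~M. Newman (1993). Percolation methods for disordered quantum Ising models. In \emph{Phase Transitions: Mathematics, Physics, Biology,\dots} (R.~Koteck\'y, ed.). World Scientific.

\bibitem[Andjel(1992)]{andjel}
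E.~D. Andjel (1992). Survival of multidimensional contact process in random environments. \emph{Bol. Soc. Brasil. Mat.} \textbf{23}, 109--119.

\bibitem[Bezuidenhout and Grimmett(1990)]{bg}
C.~Bezuidenhout and G.~Grimmett (1990). The critical contact process dies out. \emph{Ann. Probab.} \textbf{18}, 1462--1482.

\bibitem[Bhamidi et~al.(2021)]{bnns}
S.~Bhamidi, D.~Nam, O.~Nguyen and A.~Sly (2021). Survival and extinction of epidemics on random graphs with general degree. \emph{Ann. Probab.} \textbf{49}, 244--286.

\bibitem[Bramson et~al.(1991)]{bds}
M.~Bramson, R.~Durrett and R.~H. Schonmann (1991). The contact process in a random environment. \emph{Ann. Probab.} \textbf{19}, 960--983.

\bibitem[Cox et~al.(1993)]{cggk}
J.~T. Cox, A.~Gandolfi, P.~S. Griffin and H.~Kesten (1993). Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} \textbf{3}, 1151--1169.

\bibitem[Ganguly et~al.(2024)]{ggn}
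S.~Ganguly, V.~Ginsburg and K.~Nam (2024). Last passage percolation in hierarchical environments. Preprint.

\bibitem[Harris(1974)]{harris}
T.~E. Harris (1974). Contact interactions on a lattice. \emph{Ann. Probab.} \textbf{2}, 969--988.

\bibitem[Hooyberghs et~al.(2003)]{hiv}
J.~Hooyberghs, F.~Igl\'oi and C.~Vanderzande (2003). Strong disorder fixed point in absorbing-state phase transitions. \emph{Phys. Rev. Lett.} \textbf{90}, 100601.

\bibitem[Jones(1990)]{jones}
P.~W. Jones (1990). Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} \textbf{102}, 1--15.

\bibitem[Kesten(1986)]{kesten}
H.~Kesten (1986). Aspects of first passage percolation. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. \textbf{1180}, 125--264. Springer.

\bibitem[Klein(1994)]{klein}
A.~Klein (1994). Extinction of contact and percolation processes in a random environment. \emph{Ann. Probab.} \textbf{22}, 1227--1251.

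\bibitem[Last and Penrose(2018)]{lp}
G.~Last and M.~Penrose (2018). \emph{Lectures on the Poisson Process}. Cambridge University Press.

\bibitem[Liggett(1991)]{ligg91}
T.~M. Liggett (1991). Spatially inhomogeneous contact processes. In \emph{Spatial Stochastic Processes}, Progr. Probab. \textbf{19}, 105--140. Birkh\"auser.

\bibitem[Liggett(1992)]{ligg92}
T.~M. Liggett (1992). The survival of one-dimensional contact processes in random environments. \emph{Ann. Probab.} \textbf{20}, 696--723.

\bibitem[Liggett(1999)]{ligg99}
T.~M. Liggett (1999). \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer.

\bibitem[Ma et~al.(1979)]{mdh}
S.-K. Ma, C.~Dasgupta and C.-K. Hu (1979). Random antiferromagnetic chain. \emph{Phys. Rev. Lett.} \textbf{43}, 1434--1437.

\bibitem[Martin(2002)]{martin}
J.~B. Martin (2002). Linear growth for greedy lattice animals. \emph{Stochastic Process. Appl.} \textbf{98}, 43--66.

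\bibitem[M\'enard and Singh(2016)]{ms}
L.~M\'enard and A.~Singh (2016). Percolation by cumulative merging and phase transition for the contact process on random graphs. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{49}, 1189--1238.

\bibitem[Newman and Volchan(1996)]{nv}
C.~M. Newman and S.~B. Volchan (1996). Persistent survival of one-dimensional contact processes in random environments. \emph{Ann. Probab.} \textbf{24}, 411--421.

\bibitem[Puha(1999)]{puha}
A.~L. Puha (1999). A reversible nearest particle system on the homogeneous tree. \emph{J. Theoret. Probab.} \textbf{12}, 217--254.

\bibitem[Remenik(2008)]{remenik}
D.~Remenik (2008). The contact process in a dynamic random environment. \emph{Ann. Appl. Probab.} \textbf{18}, 2392--2420.

\bibitem[Schapira and Valesin(2017)]{sv}
B.~Schapira and D.~Valesin (2017). Extinction time for the contact process on general graphs. \emph{Probab. Theory Related Fields} \textbf{169}, 871--899.

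\bibitem[Tim\'ar(2013)]{timar}
\'A.~Tim\'ar (2013). Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} \textbf{141}, 475--480.

\end{thebibliography}

\end{document}
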